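\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inc}{\operatorname{inc}}

\begin{document}

\title[Partial data problems for quasilinear elliptic systems]{Partial data inverse problems for quasilinear elliptic systems with saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a saturating constitutive law of a quasilinear elliptic system in dimension $n\ge 3$ is determined, up to the natural gauge, by the Dirichlet--to--Neumann map on any open piece of the boundary. The number of equations and the anisotropy are arbitrary, and the law is only measurable in space and Lipschitz in the gradient. Neither the domain nor the linear part is known in advance. The linear system which governs high fields is assumed to be smooth and to have the unique continuation property. For nonlinear anisotropic elasticity there is no gauge, and the input and observation sets may be disjoint. The proof rests on the density in measure of gradients of solutions, which turns equality of boundary data into an isomorphism of measure algebras.
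\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega$ be a bounded domain in $\R^n$, $n\ge 3$, with smooth boundary, and let $\E=\R^{m\times n}$, $m\ge 1$, carry the Euclidean scalar product. This paper concerns the quasilinear system
\begin{equation}
\label{eq_system}
\begin{cases}
\div J(x,\nabla u)=0&\text{in}\quad\Omega,\\
u=f&\text{on}\quad\p\Omega,
\end{cases}
\end{equation}
for $u:\Omega\to\R^m$. When $m=1$ and $J(x,\eta)=\gamma(x,\eta)\eta$, it is the quasilinear conductivity equation. The case $m=2$ includes complex anisotropic conductivities. The law $J:\Omega\times\E\to\E$ is subject to four conditions.
\begin{itemize}
\item[(i)] $J$ is measurable in $x$, $J(x,0)=0$, and for some $c,C>0$,
\begin{gather*}
(J(x,\eta)-J(x,\eta'))\cdot(\eta-\eta')\ge c|\eta-\eta'|^2,\\
|J(x,\eta)-J(x,\eta')|\le C|\eta-\eta'|.
\end{gather*}
\item[(ii)] $J$ saturates. That is, $J(x,\eta)=A(x)\eta+N(x,\eta)$, where the linear map $A(x):\E\to\E$ is smooth on $\overline\Omega$, $N$ is bounded, and
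\[
N(x,\eta+\zeta)-N(x,\eta)\to 0\quad\text{as }|\eta|\to\infty,
\]
for almost every $x$ and every $\zeta\in\E$.
\item[(iii)] For almost every $x$, the map $J(x,\cdot)$ is not linear.
\item[(iv)] $A$ has a smooth extension to a neighborhood of $\overline\Omega$ in which $L=-\div A\nabla$ and its formal adjoint $L^*$ have the unique continuation property: a solution in a connected open set which vanishes in a non-empty open subset is zero.
\end{itemize}
We call $A$ the high-field tensor. By (i) and (ii), $A\eta\cdot\eta\ge c|\eta|^2$ on $\overline\Omega$. The limit in (ii) holds, for instance, if $\p_\eta J(x,\eta)\to A(x)$ as $|\eta|\to\infty$.

Let $\Gamma\subset\p\Omega$ be open and non-empty. Functions in $C_0^\infty(\Gamma;\R^m)$ are extended by zero to $\p\Omega$. For each such $f$, the problem \eqref{eq_system} has exactly one solution $u_f\in H^1(\Omega;\R^m)$, see Appendix \ref{app_wellposed}. The partial Dirichlet--to--Neumann map is given by
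\begin{equation}
\label{eq_DN}
\langle\Lambda_J^\Gamma(f),h\rangle=\int_\Omega J(x,\nabla u_f)\cdot\nabla\chi\,dx,\quad f,h\in C_0^\infty(\Gamma;\R^m),
\end{equation}
where $\chi\in H^1(\Omega;\R^m)$ is any function with trace $h$.

Two operations leave this map unchanged. One is the pullback by a diffeomorphism $F$ fixing $\Gamma$,
\[
(F^*J)(x,\eta)=|\det F'(x)|\,J\big(F(x),\eta F'(x)^{-1}\big)F'(x)^{-T}.
\]
The other is the addition of $K(x)\eta$, where $K$ is a \emph{null tensor}. By this we mean that $K$ is smooth on $\overline\Omega$ and $\int_\Omega K\nabla u\cdot\nabla\chi\,dx=0$ for all $u,\chi\in C_0^\infty(\Omega\cup\Gamma;\R^m)$. We prove that nothing else is lost in the measurements.

\begin{thm}
\label{thm_main}
Let $\Omega_1,\Omega_2\subset\R^n$, $n\ge3$, be bounded domains with smooth boundaries, and let $\Gamma$ be a non-empty set which is open in both $\p\Omega_1$ and $\p\Omega_2$. Let $J_j$ satisfy (i)--(iv) on $\Omega_j$, $j=1,2$. Then $\Lambda_{J_1}^\Gamma=\Lambda_{J_2}^\Gamma$ if and only if there are a smooth diffeomorphism $F:\overline{\Omega_1}\to\overline{\Omega_2}$ with $F|_\Gamma=\mathrm{Id}$ and a null tensor $K$ on $\Omega_1$ such that
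\[
J_1(x,\eta)=(F^*J_2)(x,\eta)+K(x)\eta
\]
for almost every $x\in\Omega_1$ and all $\eta\in\E$.
\end{thm}

We turn to elasticity with a nonlinear stress--strain relation. Here $n=m=3$, $\E$ is the space of symmetric $3\times3$ matrices, and the gradient is replaced by the strain $\varepsilon(u)=\frac12(\nabla u+\nabla u^T)$:
\begin{equation}
\label{eq_elastic}
\begin{cases}
\div J(x,\varepsilon(u))=0&\text{in}\quad\Omega,\\
u=f&\text{on}\quad\p\Omega.
\end{cases}
\end{equation}
Conditions (i)--(iv) keep their meaning, with $L=-\div A\varepsilon$. We prescribe displacements on $\Gamma$ and observe tractions on a second open set $\Gamma'\subset\p\Omega$. Thus $\Lambda_J^{\Gamma,\Gamma'}$ is defined by \eqref{eq_DN}, with $\varepsilon$ in place of $\nabla$ and with $h\in C_0^\infty(\Gamma';\R^3)$.

\begin{thm}
\label{thm_elastic}
Let $\Omega_1,\Omega_2\subset\R^3$ be bounded domains with smooth boundaries. Let $\Gamma,\Gamma'$ be non-empty, possibly disjoint, sets which are open in both $\p\Omega_1$ and $\p\Omega_2$. Let $J_j$ be stress--strain laws on $\Omega_j$ satisfying (i)--(iv), with $A_j(x)$ symmetric on $\E$. If $\Lambda_{J_1}^{\Gamma,\Gamma'}=\Lambda_{J_2}^{\Gamma,\Gamma'}$, then $\Omega_1=\Omega_2$ and $J_1(x,\cdot)=J_2(x,\cdot)$ for almost every $x$.
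\end{thm}

\begin{rem}
The linearization at zero is not restricted by (ii)--(iv). Let $A^0(x)$ be any bounded measurable, symmetric, uniformly positive tensor. Choose $t>0$ so that $E=A^0-tI$ is uniformly positive. Then
\[
J(x,\eta)=t\eta+\frac{E(x)\eta}{(1+E(x)\eta\cdot\eta)^{1/2}}
\]
satisfies (i)--(iv), and $\p_\eta J(x,0)=A^0(x)$. In particular, Theorem \ref{thm_elastic} recovers all $21$ elastic moduli when they are merely measurable. For coefficients this rough, unique continuation fails \cite{Miller}, and the preprint \cite{OA_non} shows that the linear inverse problem is not uniquely solvable even for a scalar conductivity.
\end{rem}

\begin{rem}
\label{rem_ucp}
Condition (iv) is automatic for one equation with real or complex coefficients, by Calder\'on's uniqueness theorem \cite[Section 28.1]{Hormander}. It also holds if $A$ is real analytic near $\overline\Omega$, or if $L$ is an isotropic Lam\'e operator \cite{AITY}. Among all smooth tensors it is generic, see Appendix \ref{app_generic}. The tensor $A$ is one of the unknowns in both theorems.
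\end{rem}

\begin{rem}
Kian, Krupchyk and Uhlmann \cite{KKU} recovered from an arbitrary boundary patch the holomorphic scalar conductivities $\gamma(x,u,\omega\cdot\nabla u)$ whose linear part is the Laplacian. More general dependence on the gradient is treated in \cite{CFKKU} and \cite{CF} with full data, and in \cite{WZ} with partial data in the plane. For one linear equation with smooth real anisotropic coefficients, uniqueness from a patch has been announced in \cite{OA_patch}, and that method was adapted to the weighted $p$-Laplacian in \cite{QXZZ}.

For systems, the results known to us need special structure. They cover operators of Laplace type \cite{OA_conn}, isotropic elasticity \cite{NU}, \cite{ER}, \cite{OA_Lame}, \cite{DD}, piecewise constant anisotropic elasticity \cite{CHN}, and nonlinear materials which are isotropic \cite{NS} or independent of $x$ \cite{JK}. Theorems \ref{thm_main} and \ref{thm_elastic} allow any coupling between the equations and any anisotropy. None of the results in this remark is used in their proofs.
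\end{rem}

\begin{rem}
Theorem \ref{thm_main} is false without (iii), and also without the limit in (ii). To see this, take two uncoupled scalar equations, either both linear or both saturating, and pull back only the second by a diffeomorphism fixing the boundary. We also stress that our proofs use Dirichlet data of arbitrarily large size. They do not solve the linear inverse problem for general systems, and they do not cover laws with unbounded $N$.
\end{rem}

The works \cite{FO}, \cite{LLLS}, \cite{KKU} exploit nonlinearity by differentiating the data at zero, which leads to density questions for products of solutions. We use the boundedness of $N$ instead. It makes the measurements insensitive to what the field does on a set of small measure, so the relevant topology is that of convergence in measure.

To treat both problems together, write $D=\nabla$ for \eqref{eq_system} and $D=\varepsilon$ for \eqref{eq_elastic}, and put $\Gamma'=\Gamma$ in the first case. Let $\cF=C_0^\infty(\Gamma;\R^m)$ and $\cH=C_0^\infty(\Gamma';\R^m)$. For $f\in\cF$ and $h\in\cH$, let $v_f$ and $v_h^*$ solve $Lv_f=0$ and $L^*v_h^*=0$ with boundary values $f$ and $h$. The density result that we need is the following.

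\begin{thm}
\label{thm_density}
Let $A$ be smooth and positive on $\overline\Omega$ and satisfy (iv). Then every measurable field $\varphi:\Omega\to\E$ is a limit in measure of fields $Dv_f$, $f\in\cF$.
\end{thm}

Thus the boundary data tell us how the medium responds to an arbitrary measurable field. We show that the responses detect convergence in measure and inclusion of supports. Two media with equal data therefore have isomorphic measure algebras, and this matches their points.

\begin{thm}
\label{thm_points}
Under the assumptions of Theorem \ref{thm_main} or Theorem \ref{thm_elastic}, let the two Dirichlet--to--Neumann maps be equal. Then there are open dense sets $\Omega_j'\subset\Omega_j$, a smooth diffeomorphism $F:\Omega_1'\to\Omega_2'$, and smooth invertible maps $B(x):\E\to\E$ such that
\begin{equation}
\label{eq_match}
(Dv_{2,f})(F(x))=B(x)Dv_{1,f}(x),\quad x\in\Omega_1',\ f\in\cF.
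\end{equation}
If $x_k\in\Omega_1'$ converge to a point of $\Omega_1\setminus\Omega_1'$, all cluster points of $F(x_k)$ lie on $\p\Omega_2$. The same holds for $F^{-1}$, with the indices interchanged.
\end{thm}

The compatibility equations for gradients, or for strains, then reduce $(F,B)$ to the gauge and identify $L$. Finally, $N$ is recovered by saturating the medium everywhere outside a small ball.

Several tools are borrowed. Describing a point by evaluating solutions there is the Poisson embedding idea of Lassas, Liimatainen and Salo \cite{LLS}. The duality arguments of Section \ref{sec_density} go back to Lax \cite{Lax} and Malgrange \cite{Malgrange}. Their versions for one boundary patch and for finite jets appear in \cite{DKSU}, \cite{KKU}, \cite{LLS}, \cite{OA_patch}. Proposition \ref{prop_composition} was suggested by Kwapie\'n's description of operators on spaces of measurable functions \cite{Kwapien}. Large gradients were used to recover non-analytic conductivities independent of $x$ in \cite{Shankar}.

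Sections \ref{sec_density} and \ref{sec_points} contain the proofs of Theorems \ref{thm_density} and \ref{thm_points}. From these we derive Theorem \ref{thm_main} in Section \ref{sec_main} and Theorem \ref{thm_elastic} in Section \ref{sec_elastic}. The two appendices deal with the forward problem and with condition (iv).

\section{Proof of Theorem \ref{thm_density}}
\label{sec_density}

Write $a(u,\chi)=\int ADu\cdot D\chi\,dx$. This form is coercive on $H_0^1$, by the Poincar\'e and Korn inequalities. For $b\in\R^m$, let $D_\xi b$ denote $b\otimes\xi$ if $D=\nabla$, and its symmetric part if $D=\varepsilon$. The principal symbol $L(x,\xi)b=(A(x)D_\xi b)\xi$ is invertible for $\xi\ne0$. All statements of this section remain true when $(L,\Gamma)$ and $(L^*,\Gamma')$ are interchanged.

Given a non-empty open set $\sigma\subset\Gamma$, push $\p\Omega$ slightly outwards over a compact subset of $\sigma$. This gives a smooth domain $\Omega^+\supset\Omega$, on whose closure $A$ is positive and (iv) holds, such that $U=\Omega^+\setminus\overline\Omega$ is non-empty. Let $\cG$ be the inverse of $L$ in $\Omega^+$ with zero boundary values. Then
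\begin{equation}
\label{eq_sources}
s\in C_0^\infty(U)\quad\Longrightarrow\quad \cG s|_\Omega=v_f\ \text{ for some }f\in C_0^\infty(\sigma).
\end{equation}

\subsection{Two consequences of unique continuation}

\begin{lem}
\label{lem_silent}
Let $V\subset\Omega$ be a finite union of disjoint closed balls. Let $q\in L^2(\Omega;\E)$ vanish outside $V$ and satisfy $\int q\cdot Dv_f\,dx=0$ for all $f\in\cF$. Define $w\in H_0^1(\Omega)$ by $a(\chi,w)=\int q\cdot D\chi\,dx$, $\chi\in H_0^1(\Omega)$. Then $w=0$ outside $V$.
\end{lem}

\begin{proof}
Let $w^+$ solve the same problem in $\Omega^+$. By \eqref{eq_sources}, for $s\in C_0^\infty(U)$,
\[
\int s\cdot w^+dx=a(\cG s,w^+)=\int q\cdot D\cG s\,dx=0.
\]
Thus $w^+=0$ in $U$. As $L^*w^+=0$ in the connected set $\Omega^+\setminus V$, we have $w^+=0$ there. Hence $w^+\in H_0^1(\Omega)$, and $w^+=w$.
\end{proof}

\begin{lem}
\label{lem_jets}
(a) Let $\sigma\subset\Gamma$ be open and non-empty, let $x_1,\dots,x_l\in\Omega$ be distinct, and let $p\in\p\Omega\setminus\overline\sigma$. Then $v_f(x_i)$, $\nabla v_f(x_i)$, $1\le i\le l$, and the normal derivative $\p_\nu v_f(p)$ can all be prescribed at once, with $f\in C_0^\infty(\sigma)$.

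(b) Let $x\in\Omega$, and let $\ell(u)$ be a linear combination of the derivatives of $u$ at $x$ of order at most $r$, $r\ge2$. If $\ell(v_f)=0$ for all $f\in\cF$, then $\ell(u)=(WLu)(x)$ for a unique constant coefficient operator $W$ of order at most $r-2$.
\end{lem}

\begin{proof}
(a) Let $\ell$ be a linear combination of the listed quantities which vanishes on all these $v_f$. For $n<q<\infty$, the operator $\cG$ is bounded from $L^q(\Omega^+)$ to $W^{2,q}(\Omega^+)\subset C^1(\overline{\Omega^+})$, see \cite{ADN}. Hence $\ell(\cG s)=\int w\cdot s\,dx$ with $w\in L^{q'}(\Omega^+)$. We have $w=0$ in $U$ by \eqref{eq_sources}, and $L^*w=0$ in $\Omega^+\setminus\{x_1,\dots,x_l\}$. Elliptic regularity and (iv) give $w=0$ almost everywhere. So $\ell$ vanishes on all smooth functions with zero boundary values on $\p\Omega^+$, and all its coefficients are zero.

(b) The distribution $w(s)=\ell(\cG s)$ vanishes in $U$ and satisfies $L^*w=\ell$. By (iv) it is supported at $x$. If $w\neq0$ has order $k$, then $L^*w$ has order exactly $k+2$, since the principal symbol is invertible. This gives the bound on the order and the uniqueness.
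\end{proof}

Suppose that a differential operator $Q$ of order $r$, with smooth coefficients in an open subset of $\Omega$, annihilates all $v_f$. By (b),
\begin{equation}
\label{eq_division}
Q=WL,\quad \text{with $W$ of order at most $r-2$}.
\end{equation}
The coefficients of $W$ are smooth, because they solve a linear system whose matrix is injective and smooth in $x$.

\subsection{Completion of the proof of Theorem \ref{thm_density}}

We may assume that $\varphi$ is continuous. Let $\delta>0$. For each $x\in\Omega$, Lemma \ref{lem_jets}(a) gives $f$ with $Dv_f(x)=\varphi(x)$. By Vitali's covering theorem there are disjoint closed balls $V_1,\dots,V_l\subset\Omega$, with union $V$, and $f_1,\dots,f_l\in\cF$ such that
\[
|\Omega\setminus V|<\delta,\qquad |Dv_{f_i}-\varphi|<\delta\ \text{ on }V_i.
\]
Choose $v\in C_0^\infty(\Omega)$ equal to $v_{f_i}$ near $V_i$ for each $i$. Let $q\in L^2(V;\E)$ be orthogonal to all $Dv_f$, and let $w$ be as in Lemma \ref{lem_silent}. Since $w$ is supported in $V$, where $Lv=0$, we get
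\[
\int q\cdot Dv\,dx=a(v,w)=\int Lv\cdot w\,dx=0.
\]
Therefore $Dv|_V$ is an $L^2(V)$ limit of fields $Dv_f$. Letting $\delta\to0$ proves the theorem. \qed

\section{Proof of Theorem \ref{thm_points}}
\label{sec_points}

\subsection{The response to a measurable field}

In this subsection $J$ satisfies (i) and (ii). Let $\cM$ be the space of measurable fields $\Omega\to\E$, modulo null sets. It is complete for the metric given by $\|\varphi\|_0=\|\min(1,|\varphi|)\|_{L^2}$, which defines convergence in measure.

We call a sequence $\zeta_k\in\cM$ \emph{bounded} if $\sup_k|\{|\zeta_k|>t\}|\to0$ as $t\to\infty$. Equivalently, $t_k\zeta_k\to0$ in $\cM$ whenever $t_k\to0$. Thus continuous linear maps preserve boundedness. We write $\varphi_k\to\infty$ if $|\{|\varphi_k|\le t\}|\to0$ for every $t$. The variable $x$ in $N(x,\varphi(x))$ will often be omitted. Note that $N(0)=0$.

For $\varphi\in\cM$, let $w=w(\varphi)\in H_0^1(\Omega)$ be the unique solution of
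\begin{equation}
\label{eq_w}
a(w,\chi)+\int N(\varphi+Dw)\cdot D\chi\,dx=0,\quad\chi\in H_0^1(\Omega),
\end{equation}
see Appendix \ref{app_wellposed}. As $N$ is bounded, $\|Dw\|_{L^2}\le C$ independently of $\varphi$. Put
\[
P(\varphi)=N(\varphi+Dw(\varphi)),\qquad S(\varphi;h)=\int P(\varphi)\cdot Dv_h^*\,dx,\quad h\in\cH.
\]
We have $u_f=v_f+w(Dv_f)$. Taking $\chi=v_h^*$ in \eqref{eq_DN}, and writing $\Lambda$ for the Dirichlet--to--Neumann map, we obtain
\[
\langle\Lambda(f),h\rangle=a(v_f,v_h^*)+S(Dv_f;h).
\]
The first term is linear in $f$, and the second is bounded. Hence two media with equal data satisfy
\begin{equation}
\label{eq_split}
a_1(v_{1,f},v_{1,h}^*)=a_2(v_{2,f},v_{2,h}^*),\qquad S_1(Dv_{1,f};h)=S_2(Dv_{2,f};h).
\end{equation}

\begin{lem}
\label{lem_response}
(a) $|S(\varphi';h)-S(\varphi;h)|\le C_h\|\varphi'-\varphi\|_0$ for all $\varphi,\varphi'\in\cM$.

(b) If $\varphi_k\to\infty$ and $(\zeta_k)$ is bounded, then $S(\varphi_k+\zeta_k;h)-S(\varphi_k;h)\to0$.

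(c) There is a map $\Phi:\cM\to\cM$ such that, for all $\psi\in\cM$,
\[
\|\Phi(\psi)-\psi\|_{L^2}\le C,\qquad P(\Phi(\psi))=N(\psi).
\]
\end{lem}

\begin{proof}
Let $w=w(\varphi)$, $w'=w(\varphi')$, and $d=N(\varphi'+Dw)-N(\varphi+Dw)$. Subtract the two equations \eqref{eq_w} and take $\chi=w'-w$. The monotonicity of $J$ gives $\|D(w'-w)\|_{L^2}\le C\|d\|_{L^2}$, and hence
\[
\|P(\varphi')-P(\varphi)\|_{L^2}\le C\|d\|_{L^2}.
\]
Since $N$ is bounded and Lipschitz, $|d|\le C\min(1,|\varphi'-\varphi|)$, which proves (a).

By the Lipschitz bound, the limit in (ii) is locally uniform in $\zeta$. In the situation of (b) we have $\varphi_k+Dw(\varphi_k)\to\infty$. So the corresponding fields $d_k$ tend to zero in measure. They are uniformly bounded, and therefore tend to zero in $L^2$.

For (c), define $y\in H_0^1(\Omega)$ by $a(y,\chi)=\int N(\psi)\cdot D\chi\,dx$, and set $\Phi(\psi)=\psi+Dy$. Then $w=-y$ solves \eqref{eq_w} with $\varphi=\Phi(\psi)$.
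\end{proof}

Part (c) has the following consequence. If $\psi=0$ on a measurable set $E$ and $\eta\in\E$, then
\begin{equation}
\label{eq_switch}
S(\Phi(\psi+1_E\eta);h)-S(\Phi(\psi);h)=\int_E N(x,\eta)\cdot Dv_h^*\,dx.
\end{equation}
Assume now (iii) and (iv) as well. By the adjoint form of Lemma \ref{lem_jets}(a), countably many of the fields $Dv_h^*$ span $\E$ at every point of $\Omega$. By (iii), $N(x,\cdot)\not\equiv0$ for almost every $x$. It follows that
\begin{equation}
\label{eq_visible}
\begin{gathered}
\text{every set of positive measure has a subset of positive measure}\\
\text{on which }N(x,\eta)\cdot Dv_h^*(x)>0,\text{ for some fixed }\eta\in\E,\ h\in\cH.
\end{gathered}
\end{equation}
From now on $\eta_0\in\E$ is a fixed unit vector.

\subsection{An isomorphism between the spaces of fields}

We now consider two media as in Theorem \ref{thm_points}.

\begin{prop}
\label{prop_T}
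There is a linear homeomorphism $T:\cM_1\to\cM_2$ such that $T(Dv_{1,f})=Dv_{2,f}$ for all $f\in\cF$, and $S_2(T\varphi;h)=S_1(\varphi;h)$ for all $\varphi\in\cM_1$, $h\in\cH$.
\end{prop}

\begin{proof}
It is enough to show that $Dv_{2,f_k}\to0$ in $\cM_2$ implies $Dv_{1,f_k}\to0$ in $\cM_1$. The converse then holds by symmetry. The map $Dv_{1,f}\mapsto Dv_{2,f}$ extends by Theorem \ref{thm_density}, and the last identity follows from \eqref{eq_split} and Lemma \ref{lem_response}(a).

Suppose that the implication fails. After passing to a subsequence and multiplying the $f_k$ by constants, we still have $Dv_{2,f_k}\to0$, while $\theta_k=Dv_{1,f_k}$ satisfies
\[
|\theta_k|\ge k\ \text{ on a set }E_k,\qquad |E_k|\ge\delta>0.
\]
By \eqref{eq_split} and Lemma \ref{lem_response}(a) for the second medium,
\begin{equation}
\label{eq_uniform}
|S_1(\varphi+\theta_k;h)-S_1(\varphi;h)|\le C_h\|Dv_{2,f_k}\|_0
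\end{equation}
for all $\varphi=Dv_{1,f}$. By density, \eqref{eq_uniform} holds for all $\varphi\in\cM_1$.

We may assume that $1_{E_k}$ converges weakly in $L^2$ to some $\vartheta\ge0$, $\vartheta\neq0$. Apply \eqref{eq_visible} to $\{\vartheta>0\}$, obtaining a subset $E$ and a pair $\eta,h$. Put
\[
\psi_k=1_{\Omega_1\setminus E_k}(k\eta_0-\theta_k),\qquad \psi_k'=\psi_k+1_{E\cap E_k}\eta.
\]
By \eqref{eq_switch},
\begin{equation}
\label{eq_positive}
S_1(\Phi_1(\psi_k');h)-S_1(\Phi_1(\psi_k);h)\to\int_E\vartheta\,N_1(x,\eta)\cdot Dv_{1,h}^*\,dx>0.
\end{equation}
On the other hand, $|\psi_k+\theta_k|\ge k$ everywhere. Hence $\Phi_1(\psi_k)+\theta_k\to\infty$, and $\Phi_1(\psi_k')+\theta_k$ differs from it by a bounded sequence. Lemma \ref{lem_response}(b) gives
\[
S_1(\Phi_1(\psi_k')+\theta_k;h)-S_1(\Phi_1(\psi_k)+\theta_k;h)\to0.
\]
By \eqref{eq_uniform} we may delete $\theta_k$ from both terms. This contradicts \eqref{eq_positive}.
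\end{proof}

\begin{prop}
\label{prop_composition}
There are a measurable bijection $F$ between subsets of full measure of $\Omega_1$ and $\Omega_2$, preserving null sets in both directions, and measurable linear maps $B(x)$ such that $(T\varphi)(F(x))=B(x)\varphi(x)$ almost everywhere, for each $\varphi\in\cM_1$.
\end{prop}

\begin{proof}
In either medium, a field $\theta$ is non-zero almost everywhere if and only if
\begin{equation}
\label{eq_full}
S(k\theta+\zeta_k;h)-S(k\theta;h)\to0\quad\text{for all $h$ and all bounded }(\zeta_k).
\end{equation}
Necessity of \eqref{eq_full} is Lemma \ref{lem_response}(b). Conversely, suppose that $\theta$ vanishes on a set of positive measure, and take $E,\eta,h$ from \eqref{eq_visible}. Both $\Phi(k\theta)$ and $\Phi(k\theta+1_E\eta)$ differ from $k\theta$ by bounded sequences. By \eqref{eq_switch} their responses differ by a positive constant, so \eqref{eq_full} fails.

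Property \eqref{eq_full} is preserved by $T$ and $T^{-1}$. Hence so is the property of being non-zero almost everywhere.

Write $[\theta]$ for the set $\{\theta\ne0\}$, modulo null sets. We have $[\theta+t\omega]=[\theta]\cup[\omega]$ for all but countably many $t\in\R$, since the sets $\{\theta+t\omega=0,\ \omega\neq0\}$ are disjoint. Therefore $[\theta]\cup[\omega]=\Omega$ if and only if some $\theta+t\omega$ is non-zero almost everywhere. Moreover, $[\zeta]\subset[\theta]$ if and only if every $\omega$ with $[\zeta]\cup[\omega]=\Omega$ also satisfies $[\theta]\cup[\omega]=\Omega$. It follows that $T$ and $T^{-1}$ preserve the relation $[\zeta]\subset[\theta]$.

Consequently $[\theta]\mapsto[T\theta]$ is a well defined order isomorphism, and hence a Boolean isomorphism, between the measure algebras of $\Omega_1$ and $\Omega_2$. By the theorem of von Neumann and Sikorski \cite[Theorem 15.10]{Kechris}, such an isomorphism has the form $E\mapsto F(E)$, with $F$ as in the statement.

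The fields $T(1_E\varphi)$ and $T(1_{\Omega_1\setminus E}\varphi)$ vanish outside $F(E)$ and on $F(E)$, respectively. Thus $T(g\varphi)=(g\circ F^{-1})T\varphi$ for $g=1_E$. By linearity and continuity this holds for all measurable scalar functions $g$. Expanding $\varphi$ in a constant basis of $\E$ gives the result.
\end{proof}

\subsection{From a measurable map to a smooth one}

For $x\in\overline{\Omega_j}$, define $e_j(x):\cF\to\E$ by $e_j(x)f=Dv_{j,f}(x)$. By Lemma \ref{lem_jets}(a), $e_j(x)$ is onto for $x\in\Omega_j$, and
\begin{equation}
\label{eq_separate}
\ker e_j(x)\not\subset\ker e_j(y),\quad x\in\Omega_j,\ y\in\overline{\Omega_j},\ y\ne x.
\end{equation}
For $y\in\p\Omega_j$ we have used here that $e_j(y)f=D_\nu(\p_\nu v_{j,f}(y))$ when $f$ vanishes near $y$.

Apply Proposition \ref{prop_composition} to $\varphi=Dv_{1,f}$, with $f$ in a countable dense subset of $\cF$. We get $e_2(F(x))=B(x)e_1(x)$ for almost every $x$. Since $e_2(F(x))$ is onto, $B(x)$ is invertible.

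Let $\Omega_1'$ be the set of all $x\in\Omega_1$ such that $\ker e_1(x)=\ker e_2(y)$ for some $y\in\Omega_2$, and define $\Omega_2'$ likewise. Both sets have full measure. The point $y$ is unique by \eqref{eq_separate}, and we denote it by $F(x)$ from now on. Then $F:\Omega_1'\to\Omega_2'$ is a bijection.

Suppose that $x_k\in\Omega_1'$, $x_k\to x\in\Omega_1$, and $F(x_k)\to y\in\overline{\Omega_2}$. We claim that
\begin{equation}
\label{eq_limit}
\ker e_1(x)\subset\ker e_2(y).
\end{equation}
Choose a finite dimensional subspace of $\cF$ on which $e_1(x)$ is bijective. If $e_1(x)f=0$, there are $g_k\to0$ in this subspace with $e_1(x_k)(f+g_k)=0$ for large $k$. Then $e_2(F(x_k))(f+g_k)=0$, and \eqref{eq_limit} follows.

If $y\in\Omega_2$, the two kernels in \eqref{eq_limit} have the same codimension, so $x\in\Omega_1'$. This proves the assertion of Theorem \ref{thm_points} about cluster points. If $x\in\Omega_1'$, then \eqref{eq_separate} and \eqref{eq_limit} give $y=F(x)$, so $F$ is continuous. In particular, each $x\in\Omega_1'$ has a neighborhood $O$ such that $F(O\cap\Omega_1')$ is relatively compact in $\Omega_2$. Since $\Omega_1'$ is dense, $O\subset\Omega_1'$. Thus $\Omega_1'$ is open.

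It remains to prove smoothness. Fix $x_0\in\Omega_1'$ and $y_0=F(x_0)$. Choose $f_i\in\cF$ such that the $e_1(x_0)f_i$ form a basis of $\E$. Then so do the $e_2(y_0)f_i$. For $g\in\cF$, define smooth functions near $x_0$ and $y_0$ by
\[
e_j(x)g=\sum_i c_{j,i}^g(x)\,e_j(x)f_i,\quad j=1,2.
\]
Equality of the kernels means that $c_{1,i}^g=c_{2,i}^g\circ F$.

Suppose that a vector $X\neq0$ is annihilated by the differentials at $y_0$ of all the $c_{2,i}^g$. Then $\p_XDv_{2,g}(y_0)$ is a fixed linear function of $Dv_{2,g}(y_0)$. By Lemma \ref{lem_jets}(b), there is a matrix $W$ with
\[
(X\cdot\xi)D_\xi b=WL_2(y_0,\xi)b\quad\text{for all }\xi,b.
\]
Taking $\xi\ne0$ orthogonal to $X$ gives $W=0$, which is absurd. Hence $n$ of the functions $c_{2,i}^g$ are local coordinates at $y_0$, and $F$ is smooth. By symmetry so is $F^{-1}$. The map $B(x)$ which sends $e_1(x)f_i$ to $e_2(F(x))f_i$ is smooth and invertible and satisfies \eqref{eq_match}. \qed

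\section{Proof of Theorem \ref{thm_main}}
\label{sec_main}

The sufficiency of the condition follows by changing variables in \eqref{eq_DN}, because $C_0^\infty(\Omega_1\cup\Gamma)$ is dense in a subspace of $H^1(\Omega_1)$ containing all $u_f$. Assume that the maps are equal, and take $F$ and $B$ from Theorem \ref{thm_points}.

\subsection{The change of variables}

Put $\tilde B(x)\eta=(B(x)\eta)F'(x)$, so that $\nabla(v_{2,f}\circ F)=\tilde B\nabla v_{1,f}$. Regard the rows of a matrix field as one-forms. The operator $Qu=d(\tilde B\nabla u)$ annihilates all $v_{1,f}$, so $Q=WL_1$ with a matrix $W(x)$, by \eqref{eq_division}. At the level of principal symbols,
\[
\xi\wedge\tilde B(b\otimes\xi)=-WL_1(x,\xi)b.
\]
Since $L_1(x,\xi)$ is onto, $\xi\wedge Wb'=0$ for all $\xi$ and all $b'\in\R^m$. As $n\ge3$, this forces $W=0$.

Each row of $\tilde B(b\otimes\xi)$ is therefore parallel to $\xi$ and linear in $\xi$. Hence $\tilde B\eta=G(x)\eta$ with an invertible $m\times m$ matrix $G(x)$. Now $Q=0$ reads $dG\wedge du=0$ for all $u$, so $G$ is locally constant. On a connected component $O$ of $\Omega_1'$ we obtain
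\begin{equation}
\label{eq_affine}
v_{2,f}\circ F=Gv_{1,f}+\rho_f,\quad f\in\cF,
\end{equation}
with constant vectors $\rho_f$. The next lemma will be used for elasticity too.

\begin{lem}
\label{lem_finite}
Let $O$ be a component of $\Omega_1'$ on which \eqref{eq_affine} holds. Assume that $G$ is continuous and invertible on $\overline O$, and that all $\rho_f$ belong to a subspace of $C(\overline O;\R^m)$ of finite dimension $d$. Then $\Omega_1\setminus O$ is finite. If $d=0$, then $O=\Omega_1$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_l$ be distinct points of $Z=\p O\cap\Omega_1$. They do not belong to $\Omega_1'$, so $F|_O$ has a cluster point $y_i\in\p\Omega_2$ at each $x_i$. Choose a non-empty open set $\sigma\subset\Gamma$ avoiding the $y_i$. For $f\in C_0^\infty(\sigma)$ we get $G(x_i)v_{1,f}(x_i)=-\rho_f(x_i)$. By Lemma \ref{lem_jets}(a), $lm\le d$. Thus $Z$ is finite, and it is empty if $d=0$. The set $O$ is open and closed in the connected set $\Omega_1\setminus Z$, so the two coincide.
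\end{proof}

For each $p\in\Gamma$, choose any cluster point $p'\in\overline{\Omega_2}$ of $F$ at $p$. If $p,q\in\Gamma$ are distinct, \eqref{eq_affine} gives
\begin{equation}
\label{eq_two}
v_{2,f}(p')-v_{2,f}(q')=G(f(p)-f(q)),\quad f\in\cF.
\end{equation}
In particular $p'\ne q'$. If $p'$ or $q'$ were in $\Omega_2$, Lemma \ref{lem_jets}(a) would give an $f$, vanishing at these four points wherever it is defined, for which the left side is not zero. So $p',q'\in\p\Omega_2$, and the left side of \eqref{eq_two} is $f(p')-f(q')$. Taking $f$ concentrated near $p$, we see that $p\in\{p',q'\}$. Since $q\mapsto q'$ is injective, we may choose $q$ with $q'\neq p$. Hence $p'=p$.

We have shown that $F(x)\to p$ as $x\to p\in\Gamma$, and so $f=Gf+\rho_f$ on $\Gamma$. If $f$ has small support, it follows that $\rho_f=0$. Such $f$ span $\cF$. Thus $\rho_f=0$ for all $f$, and $G=I$. Lemma \ref{lem_finite} gives $\Omega_1'=\Omega_1$, and by symmetry $\Omega_2'=\Omega_2$. Hence $F:\Omega_1\to\Omega_2$ is a diffeomorphism with
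\begin{equation}
\label{eq_same}
v_{2,f}\circ F=v_{1,f},\quad f\in\cF.
\end{equation}

At a point $p\in\Gamma$, the gradient of $v_{j,f}$ can be prescribed arbitrarily. Indeed, we first fix the tangential derivatives by choosing $f$ near $p$, and then correct the normal derivative by Lemma \ref{lem_jets}(a). So components of $n$ solutions $v_{2,f}$ are coordinates near $p$, up to the boundary. By \eqref{eq_same}, $F$ is smooth up to $\Gamma$. The same argument applies to $F^{-1}$.

\subsection{The high-field tensor}

Let $\tilde A=F^*A_2$, which is smooth on $\Omega_1\cup\Gamma$, and let $\tilde L$ and $\tilde a$ be the corresponding operator and form. By \eqref{eq_same} and \eqref{eq_division}, $\tilde L=ML_1$ for a matrix function $M$. Comparing principal symbols shows that $M$ is smooth up to $\Gamma$.

The first identity in \eqref{eq_split} says that $(\tilde A\nabla v_{1,f})\nu=(A_1\nabla v_{1,f})\nu$ on $\Gamma$. As the gradient is arbitrary, $(\tilde A\eta)\nu=(A_1\eta)\nu$ on $\Gamma$ for all $\eta$. Taking $\eta=b\otimes\nu$ gives $M=I$ on $\Gamma$. Green's formula now yields
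\[
\tilde a(u,\chi)=a_1(u,M^T\chi),\quad u,\chi\in C_0^\infty(\Omega_1\cup\Gamma).
\]
Let $\chi$ be equal to a constant vector $b$ near $\supp u$. We see that $w=M^Tb-b$ satisfies $a_1(u,w)=0$ for all such $u$. Also $w|_\Gamma=0$. The extension of $w$ by zero therefore solves $L_1^*w=0$ in $\Omega_1^+$, and $w=0$ by (iv). Thus $M=I$, and
\begin{equation}
\label{eq_forms}
\tilde a(u,\chi)=a_1(u,\chi),\quad u,\chi\in C_0^\infty(\Omega_1\cup\Gamma).
\end{equation}

Next we extend $F$ to the whole boundary. Define smooth positive symmetric matrices $\gamma_j$ on $\overline{\Omega_j}$ by $\gamma_j(x)\xi\cdot\xi=\operatorname{tr}L_j(x,\xi)$. Since $\tilde L=L_1$,
\[
\gamma_1=|\det F'|\,(F')^{-1}(\gamma_2\circ F)(F')^{-T}.
\]
As $n\ge3$, this means that $F$ is an isometry for the metrics $(\det\gamma_j)^{1/(n-2)}\gamma_j^{-1}$. It extends to the metric completions $\overline{\Omega_j}$ and preserves the distance to the boundary. It therefore maps normal geodesics to normal geodesics. In boundary normal coordinates it has the form $(p,t)\mapsto(F_0(p),t)$, where $F_0$ is smooth because $F$ is smooth for $t>0$.

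So $F:\overline{\Omega_1}\to\overline{\Omega_2}$ is a smooth diffeomorphism fixing $\Gamma$. By \eqref{eq_forms}, $K=A_1-F^*A_2$ is a null tensor. The law $F^*J_2$ satisfies (i) and (ii) on $\Omega_1$, and has the same Dirichlet--to--Neumann map and the same operator $L$ as $J_1$. Theorem \ref{thm_main} is thus reduced to Proposition \ref{prop_N} below.

\subsection{The nonlinear part}

The following result covers both choices of $D$, and does not require (iii).

\begin{prop}
\label{prop_N}
Let $J_1,J_2$ satisfy (i) and (ii) on the same domain $\Omega$. Assume that $L_1=L_2$, that $A_1$ satisfies (iv), and that the Dirichlet--to--Neumann maps agree for $f\in\cF$, $h\in\cH$. Then $N_1(x,\cdot)=N_2(x,\cdot)$ for almost every $x$.
\end{prop}

\begin{proof}
The solutions $v_f$, $v_h^*$ and the form $a$ on $H_0^1(\Omega)$ are common to the two media. We compute $a$ using $A_2$. By \eqref{eq_split}, Theorem \ref{thm_density} and Lemma \ref{lem_response}(a), $S_1=S_2$ on $\cM$. Call $q\in L^2(\Omega;\E)$ \emph{silent} if $\int q\cdot Dv_h^*\,dx=0$ for all $h\in\cH$.

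\emph{Step 1. Saturation of the whole domain.} Let $R=N_1-N_2$. By Lemma \ref{lem_response}(b) and (c),
\begin{equation}
\label{eq_saturated}
\int R(\psi_k)\cdot Dv_h^*\,dx\to0\quad\text{whenever }\psi_k\to\infty.
\end{equation}
Put $R_k=R(\cdot,k\eta_0)$. Apply \eqref{eq_saturated} to the field equal to $k\eta_0$ where $(R_k-R_l)\cdot Dv_h^*>0$ and to $l\eta_0$ elsewhere, and also to the constant field $l\eta_0$. Subtracting, we find that the positive part of $(R_k-R_l)\cdot Dv_h^*$ tends to zero in $L^1$ as $k,l\to\infty$. Hence $R_k\cdot Dv_h^*$ is a Cauchy sequence in $L^1$.

The fields $Dv_h^*$ provide local bases of $\E$, and the $R_k$ are uniformly bounded. So $R_k$ converges in $L^2$ to a field $r$, which is silent by \eqref{eq_saturated}. Define $z_0\in H_0^1(\Omega)$ and a divergence free field $j_0$ by
\[
a(z_0,\chi)=\int r\cdot D\chi\,dx,\quad\chi\in H_0^1(\Omega),\qquad j_0=A_2Dz_0-r.
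\]

\emph{Step 2. Saturation outside a ball.} Fix $\eta\in\E$ and a closed ball $V\subset\Omega$. Let $\psi_k=\eta$ on $V$ and $\psi_k=k\eta_0$ elsewhere. Put $\varphi_k=\Phi_1(\psi_k)$ and $z_k=w_2(\varphi_k)-w_1(\varphi_k)$. Since $\varphi_k+Dw_1(\varphi_k)=\psi_k$, the field
\[
q_k=P_2(\varphi_k)-P_1(\varphi_k)=N_2(\psi_k+Dz_k)-N_1(\psi_k)
\]
is silent, and $a(z_k,\chi)=-\int q_k\cdot D\chi\,dx$ for $\chi\in H_0^1(\Omega)$.

The $Dz_k$ are bounded in $L^2$, so $q_k\to-r$ in $L^2(\Omega\setminus V)$ by (ii). The monotonicity of $J_2$ in $V$ and the positivity of $A_2$ outside $V$ give
\[
\|D(z_k-z_l)\|_{L^2(\Omega)}\le C\|q_k-q_l\|_{L^2(\Omega\setminus V)}.
\]
Thus $z_k\to z$ in $H_0^1(\Omega)$, and $q_k\to q$ in $L^2(\Omega)$. Here $q=-r$ outside $V$, and $q=N_2(\eta+Dz)-N_1(\eta)$ in $V$.

The field $q+r$ is silent and vanishes outside $V$, and $y=z-z_0$ satisfies $a(y,\chi)=-\int(q+r)\cdot D\chi\,dx$. By the adjoint form of Lemma \ref{lem_silent}, $y=0$ outside $V$. Hence $j=A_2Dy+q+r$ is divergence free and vanishes outside $V$. Testing it against $y$, and against functions which are linear near $V$, we obtain
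\begin{equation}
\label{eq_means}
\int_Vj\cdot Dy\,dx=0,\qquad\int_Vj\,dx=0,\qquad\text{and also}\quad\int_VDy\,dx=0.
\end{equation}

\emph{Step 3. Shrinking the ball.} In $V$ we have
\[
j=d+J_2(x,\eta+Dz_0+Dy)-J_2(x,\eta+Dz_0),
\]
where
\[
d=J_2(x,\eta+Dz_0)-A_2\eta-N_1(x,\eta)-j_0\in L^2(\Omega;\E)
\]
does not depend on $V$. Let $d_V$ be the mean of $d$ over $V$. The first and third identities in \eqref{eq_means}, together with (i), give $\|Dy\|_{L^2(V)}\le C\|d-d_V\|_{L^2(V)}$. The second then gives
\[
|d_V|\le C|V|^{-1/2}\|d-d_V\|_{L^2(V)},
\]
with $C$ independent of $V$. Shrinking $V$ to an $L^2$ Lebesgue point of $d$, we conclude that $d=0$ almost everywhere.

For $\eta=0$ this says that $J_2(x,Dz_0)=j_0$. As $j_0$ is divergence free, $\int J_2(x,Dz_0)\cdot Dz_0\,dx=0$. Hence $z_0=0$ and $j_0=0$. For general $\eta$, the identity $d=0$ becomes $N_2(\cdot,\eta)=N_1(\cdot,\eta)$ almost everywhere. Continuity in $\eta$ finishes the proof.
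\end{proof}

\section{Proof of Theorem \ref{thm_elastic}}
\label{sec_elastic}

Take $F$ and $B$ from Theorem \ref{thm_points}, and let $O$ be a component of $\Omega_1'$. We use the Saint-Venant operator $\inc E=\operatorname{curl}(\operatorname{curl}E)^T$ on symmetric matrix fields. Its values are symmetric, and $\inc\varepsilon(u)=0$, $\div\inc E=0$. Its symbol at $\xi\neq0$ annihilates exactly the matrices $D_\xi b$. These are the quadratic forms divisible by the linear form $\xi$. We shall also use the following elementary fact:
\begin{equation}
\label{eq_braid}
\text{if }w_{ijk}=w_{jik}=-w_{ikj}\text{ for all indices, then }w=0.
\end{equation}

\emph{Step 1. The map $F$ is projective.} The third order operator
\[
Qu=\big[\inc\big((B\varepsilon(u))\circ F^{-1}\big)\big]\circ F
\]
annihilates all $v_{1,f}$. So $Q=WL_1$, where $W$ has order at most one and takes values in symmetric matrices. Every smooth vector field $g$ is locally of the form $L_1u$. Hence $\div((Wg)\circ F^{-1})=0$ for all $g$.

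Put $\xi'=(F')^{-T}\xi$. The first order symbol of $W$, applied to a fixed vector, is a symmetric matrix which is linear in $\xi'$ and annihilates $\xi'$. It vanishes by \eqref{eq_braid}. The values of the remaining matrix $W$ annihilate every $\xi'$. Thus $W=0$ and $Q=0$.

Let $\tilde B\eta=(F')^T(B\eta)F'$. The principal symbol of $Q$ shows that $\tilde B(D_\xi b)$ is divisible by $\xi$. Since $D_\xi b=D_b\xi$, it is divisible by $b$ as well. So every $D_\xi b$ is an eigenvector of $\tilde B$. For fixed $\xi$ these matrices form a subspace, on which the eigenvalue must be constant, and any two such subspaces meet non-trivially. Hence $\tilde B=\lambda(x)I$, with $\lambda$ smooth and nowhere zero.

For a vector field $w$ on $O$, write $F_*w=((F')^{-T}w)\circ F^{-1}$. By the chain rule, the matrix
\[
Yu=(F')^T\big[B\varepsilon(u)-\varepsilon(F_*(\lambda u))\circ F\big]F'
\]
has the entries
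\[
(Yu)_{ij}=\lambda\,\big((F')^{-1}\p_i\p_jF\big)\cdot u-\tfrac12(u_i\p_j\lambda+u_j\p_i\lambda).
\]
Thus $Y$ has order zero. Because $Q=0$, the field $((F')^{-T}(Yu)(F')^{-1})\circ F^{-1}$ is annihilated by $\inc$ for every $u$. So each $Yb$ is divisible by every $\xi$, and $Y=0$.

With $\mu=|\lambda|^{-1/2}$, the equation $Y=0$ reads $\p_i\p_j(\mu F)=F\,\p_i\p_j\mu$. Differentiating and using the symmetry of third derivatives, we get
\[
\p_kF\,\p_i\p_j\mu=\p_iF\,\p_k\p_j\mu.
\]
For $k\neq i$ the vectors $\p_kF$ and $\p_iF$ are independent. Hence $\mu$ and $\mu F$ are affine on $O$, that is, $F$ is the restriction of a projective transformation. Since $F(O)$ is bounded, $\mu$ does not vanish on $\overline O$. So $F$ extends to a diffeomorphism of a neighborhood of $\overline O$, and $\lambda=\pm\mu^{-2}$ extends smoothly without zeros.

\emph{Step 2. The map $F$ is the identity.} By \eqref{eq_match} and $Y=0$, the fields $v_{2,f}$ and $F_*(\lambda v_{1,f})$ have the same strain on $F(O)$. Therefore \eqref{eq_affine} holds with $G=\lambda(F')^{-T}$ and $\rho_f=\kappa_f\circ F$, where $\kappa_f$ is an infinitesimal rigid motion. By Lemma \ref{lem_finite}, $\Omega_1\setminus O$ is finite, so $O=\Omega_1'$. It follows that $F(\overline{\Omega_1})=\overline{\Omega_2}$, and hence $F(\p\Omega_1)=\p\Omega_2$. On the boundary,
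\[
f(F(p))=G(p)f(p)+\kappa_f(F(p)),\quad p\in\p\Omega_1.
\]
If $f$ has small support, $\kappa_f$ vanishes on an open part of $\p\Omega_2$, so $\kappa_f=0$. By linearity this holds for all $f$. Taking $f$ concentrated near a point of $\Gamma$, we obtain $F(p)=p$ and $G(p)=I$ for $p\in\Gamma$.

Thus $F'=\lambda I$ on $\Gamma$, and applying this to a tangent vector gives $\lambda=\mu=1$ there. The constant matrix $(\mu F)'$ equals $I+p\otimes\nabla\mu$ for all $p\in\Gamma$, so $\nabla\mu=0$. We conclude that $F=\mathrm{Id}$ and $G=I$. Hence $\Omega_1=\Omega_2=:\Omega$ and $v_{1,f}=v_{2,f}=:v_f$.

\emph{Step 3. The laws coincide.} By \eqref{eq_division}, $L_2=ML_1$, with $M$ smooth on $\overline\Omega$. Choose non-empty open sets $\sigma\subset\Gamma$ and $\sigma'\subset\Gamma'$ with disjoint closures, and let $f\in C_0^\infty(\sigma)$. At $p\in\sigma'$, the traction of $v_f$ in the $j$th medium is $L_j(p,\nu)\p_\nu v_f(p)$. The two tractions agree by \eqref{eq_split}, and $\p_\nu v_f(p)$ is arbitrary by Lemma \ref{lem_jets}(a). So $M=I$ on $\sigma'$.

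Both operators are formally self-adjoint, whence $L_1M^T=ML_1$. Therefore $w=(M^T-I)v_f$ solves $L_1w=0$. Both of its factors vanish on $\sigma'$, so $w$ has zero Cauchy data there. Extending it by zero across $\sigma'$ and using (iv), we get $w=0$. Since $v_f(x)$ is arbitrary at each $x\in\Omega$, we have $M=I$ and $L_1=L_2$.

The components $E_{ijkl}$ of $A_1-A_2$ are symmetric in $i,j$. Equality of the principal symbols makes them antisymmetric in $j,l$. By \eqref{eq_braid}, $A_1=A_2$. Proposition \ref{prop_N} gives $N_1=N_2$, and the proof is complete. \qed

\begin{appendix}

\section{Well-posedness of the Dirichlet problem}
\label{app_wellposed}

Let $I(x,\eta)$ be measurable in $x$, satisfy the two inequalities in (i), and have $I(\cdot,0)\in L^2$. Give $H_0^1(\Omega;\R^m)$ the scalar product $\int Dw\cdot D\chi\,dx$, and define $\mathcal I(w)\in H_0^1$ by
\[
(\mathcal I(w),\chi)=\int I(x,Dw)\cdot D\chi\,dx.
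\]
The map $w\mapsto w-cC^{-2}\mathcal I(w)$ is a contraction with constant $(1-c^2/C^2)^{1/2}$. Hence $\mathcal I$ has exactly one zero.

The choice $I(x,\eta)=J(x,Dv_f(x)+\eta)$ solves \eqref{eq_system} and \eqref{eq_elastic}. The choice
\[
I(x,\eta)=A(x)\eta+N(x,\varphi(x)+\eta)=J(x,\varphi(x)+\eta)-A(x)\varphi(x)
\]
solves \eqref{eq_w}. In this case $I(\cdot,0)$ is bounded for every measurable $\varphi$.

\section{Genericity of unique continuation}
\label{app_generic}

Fix an open ball $\widetilde\Omega\supset\overline\Omega$. The smooth positive tensors on its closure form an open subset of a Fr\'echet space, and hence a Baire space. We show that (iv) holds on a residual subset. The same argument applies to symmetric tensors.

Take balls $V\subset V'\Subset V''\subset\widetilde\Omega$ with rational centers and radii, and an integer $k$. Consider the set of tensors for which $Lu=0$ has a solution in $V''$ with
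\[
u|_V=0,\qquad\|u\|_{L^2(V')}=1,\qquad\|u\|_{L^2(V'')}\le k.
\]
This set is closed, by interior elliptic estimates. It contains no polynomial tensor, since solutions are then real analytic. As polynomials are dense, it is nowhere dense. Every tensor for which $L$ fails to have the unique continuation property belongs to one of these countably many sets. The operator $L^*$ is treated in the same way.

\end{appendix}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. \textbf{17} (1964), 35--92.

\bibitem{AITY} D. D. Ang, M. Ikehata, D. D. Trong, M. Yamamoto, \emph{Unique continuation for a stationary isotropic Lam\'e system with variable coefficients}, Comm. Partial Differential Equations \textbf{23} (1998), 371--385.

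\bibitem{CF} C. C\^arstea, A. Feizmohammadi, \emph{An inverse boundary value problem for certain anisotropic quasilinear elliptic equations}, arXiv:2008.04517.

\bibitem{CFKKU} C. C\^arstea, A. Feizmohammadi, Y. Kian, K. Krupchyk, G. Uhlmann, \emph{The Calder\'on inverse problem for isotropic quasilinear conductivities}, Adv. Math. \textbf{391} (2021), 107956.

\bibitem{CHN} C. C\^arstea, N. Honda, G. Nakamura, \emph{Uniqueness in the inverse boundary value problem for piecewise homogeneous anisotropic elasticity}, SIAM J. Math. Anal. \textbf{50} (2018), 3291--3302.

\bibitem{DD} H. Diao, U. Durdiev, \emph{Unique determination of the Lam\'e parameters in three dimensions}, arXiv:2610.14741.

\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, \emph{On the linearized local Calder\'on problem}, Math. Res. Lett. \textbf{16} (2009), 955--970.

\bibitem{ER} G. Eskin, J. Ralston, \emph{On the inverse boundary value problem for linear isotropic elasticity}, Inverse Problems \textbf{18} (2002), 907--921.

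\bibitem{FO} A. Feizmohammadi, L. Oksanen, \emph{An inverse problem for a semi-linear elliptic equation in Riemannian geometries}, J. Differential Equations \textbf{269} (2020), 4683--4719.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem{JK} D. Johansson, Y. Kian, \emph{Recovery of nonlinear material parameters in a quasilinear Lam\'e system}, arXiv:2601.15881.

\bibitem{Kechris} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KKU} Y. Kian, K. Krupchyk, G. Uhlmann, \emph{Partial data inverse problems for quasilinear conductivity equations}, arXiv:2010.11409.

\bibitem{Kwapien} S. Kwapie\'n, \emph{On the form of a linear operator in the space of all measurable functions}, Bull. Acad. Polon. Sci. \textbf{21} (1973), 951--954.

\bibitem{LLLS} M. Lassas, T. Liimatainen, Y.-H. Lin, M. Salo, \emph{Inverse problems for elliptic equations with power type nonlinearities}, J. Math. Pures Appl. \textbf{145} (2021), 44--82.

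\bibitem{LLS} M. Lassas, T. Liimatainen, M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. \textbf{377} (2020), 19--67.

\bibitem{Lax} P. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. \textbf{9} (1956), 747--766.

\bibitem{Malgrange} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.

\bibitem{Miller} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. \textbf{54} (1974), 105--117.

\bibitem{NS} G. Nakamura, Z. Sun, \emph{An inverse boundary value problem for St Venant--Kirchhoff materials}, Inverse Problems \textbf{10} (1994), 1159--1163.

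\bibitem{NU} G. Nakamura, G. Uhlmann, \emph{Global uniqueness for an inverse boundary problem arising in elasticity}, Invent. Math. \textbf{118} (1994), 457--474; erratum, \textbf{152} (2003), 205--207.

\bibitem{OA_conn} OpenAI, \emph{Determination of a metric and a unitary connection from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{OA_Lame} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, 2026, github.com/openai/math.

\bibitem{OA_non} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{OA_patch} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{QXZZ} D. Qiu, X. Xu, Y. Zhao, T. Zhou, \emph{On an inverse boundary value problem for the weighted $p$-Laplace equation}, arXiv:2612.07881.

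\bibitem{Shankar} R. Shankar, \emph{Recovering a quasilinear conductivity from boundary measurements}, arXiv:1910.07890.

\bibitem{WZ} R. Wu, T. Zhou, \emph{Partial data Calder\'on problem for quasilinear conductivities in dimension 2}, arXiv:2607.17126.

\end{thebibliography}

\end{document}
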